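\documentclass{article}

\usepackage{amsmath, amssymb, amsfonts, theorem}

\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\al}{\boldsymbol{\alpha}}
\newcommand{\Num}{\mathcal{N}}
\newcommand{\Av}{\operatorname{Av}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newenvironment{proof}[1]{\noindent{\bf Proof{#1}.}}{$\bullet$\medskip}

\numberwithin{equation}{section}

\begin{document}

\title{Bound States and Maximal Ionization of Atoms\\ in the Brown--Ravenhall Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For the Brown--Ravenhall operator of $N$ electrons and a nucleus of charge $Z$ we show that the discrete spectrum is infinite for $N< Z+ 1$, finite for $N> Z+ 1$, and empty for $N> Z+ C$, where $C$ depends neither on $Z$ nor on the fine structure constant. In the last case there is no bound state at the threshold either. This proves the ionization conjecture for the model. These results, and the HVZ theorem on which they rest, hold up to and including the critical coupling.
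\end{abstract}

\section{Introduction}

A nucleus holds on to enough electrons to form a neutral atom, but it accepts very few more. A mathematical model of an atom should reproduce both facts. Its Hamiltonian should have bound states when the number $N$ of electrons does not exceed the nuclear charge $Z$, and it should have no ground state once $N- Z$ exceeds a fixed constant. The second requirement is known as the ionization conjecture.

For Schr\"odinger operators G.~Zhislin proved that the discrete spectrum is infinite if $N< Z+ 1$ \cite{Zh60}, and later studied its finiteness for negative ions \cite{Zh71}. M.~B.~Ruskai \cite{Ru} and I.~Sigal \cite{Si} showed that the number of bound electrons is finite, and E.~Lieb \cite{Li} that it is less than $2Z+ 1$. Asymptotic neutrality is due to E.~Lieb, I.~Sigal, B.~Simon and W.~Thirring \cite{LSST}; quantitative versions are in \cite{FS, SSS}. The bound $N\le Z+ C$ was established by J.~P.~Solovej in Hartree--Fock theory \cite{So}. A recent preprint of OpenAI \cite{OAI} obtains it for strictly bound states of nonrelativistic atoms, together with a version for molecules.

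Less is known about relativistic atoms. A.~Dall'Acqua and J.~P.~Solovej \cite{DS} bounded the excess charge uniformly in pseudo--relativistic Hartree--Fock theory. For the many--body Chandrasekhar operator M.~Schulz obtained $N- Z\le \frac12(\sqrt2- 1)Z+ O(Z^{1/3})$ at subcritical coupling; see the account in \cite{BS}, which also covers relativistic density functionals.

The Brown--Ravenhall operator is semibounded precisely when $Z$ does not exceed a critical value $Z_c$ (W.~Evans, P.~Perry, H.~Siedentop \cite{EPS}). For $Z< Z_c$, S.~Morozov and S.~Vugalter \cite{MV} proved the HVZ theorem and the existence of infinitely many eigenvalues when $N\le Z$. Other versions of the HVZ theorem are due to D.~Jakuba\ss a--Amundsen \cite{JA} and S.~Morozov \cite{Mo}. O.~Matte and E.~Stockmeyer \cite{MS} obtained both results for no--pair operators whose projectors contain the external field. The excess charge problem for the model is discussed in the thesis of H.~Chen \cite{Ch}, but we know of no earlier upper bound on the number of bound electrons.

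In this paper we extend the theorems of \cite{MV} to $Z\le Z_c$ and $N< Z+ 1$, and we show how far they can be extended at all. Only finitely many eigenvalues remain for $N> Z+ 1$, and none for $N> Z+ C$ (Theorem~\ref{main}).

The last statement is the main one. Following \cite{So}, we study the nuclear potential screened by the electrons. As in \cite{OAI}, we measure energies from the minimum over all particle numbers and aim at a positive lower bound for this potential. In \cite{OAI} that bound is carried outwards through successive scales by conditioning on observations of the electrons. Our route is different. We place a positive test charge of fixed size at a point $\y$ and regard the resulting change of the ground state energy as a function of $\y$. This function cannot touch a suitable Thomas--Fermi subsolution from above, so a single application of the maximum principle bounds it from below (Lemma~\ref{barrier}). The bound is a many--body counterpart of Teller's no--binding theorem, see \cite{LS}.

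Section~\ref{facts} contains the estimates which make the argument work with a non--local potential energy. They describe the removal and the addition of one electron, with errors no larger than the usual localization error. Lemma~\ref{lieb} adapts the multiplier of \cite{Li}.

\section{Preliminaries}

We use atomic units, so that the velocity of light is the inverse fine structure constant, $c= 1/\alpha$. Let $\Lambda$ be the positive spectral projector of the Dirac operator $D= -ic\al\cdot\nabla+ c^2\beta$ in $L_2(\mathbb R^3, \mathbb C^4)$, with $\al, \beta$ in the standard representation. On the range of $\Lambda$ the operator $D- c^2$ coincides with
\[
T:= \sqrt{-c^2\Delta+ c^4}- c^2.
\]
The Brown--Ravenhall operator acts in $\mathfrak H^N:= \bigwedge^N\Lambda L_2(\mathbb R^3, \mathbb C^4)$ as
\begin{equation}\label{H}
H_N= \Lambda^{\otimes N}\bigg(\sum_{n= 1}^N\Big(T_n- \frac Z{|\x_n|}\Big)+ \sum_{n< j}\frac1{|\x_n- \x_j|}\bigg)\Lambda^{\otimes N}.
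\end{equation}
Throughout the paper
\begin{equation}\label{Zc}
1\le Z\le Z_c:= \frac{2c}{\pi/2+ 2/\pi};
\end{equation}
in particular $Z< c$. We define $H_N$ as the Friedrichs extension from the space $\mathcal S_N$ of Schwartz functions in $\mathfrak H^N$, and put $H_0= 0$ on $\mathfrak H^0= \mathbb C$. The operator of \cite{MV} is unitarily equivalent to $N+ \alpha^2H_N$. Let $E_N:= \inf\sigma(H_N)$.

\begin{theorem}\label{HVZ}
Under condition \eqref{Zc}, $\sigma_{\mathrm{ess}}(H_N)= [E_{N- 1}, \infty)$ for all $N\ge 1$.
\end{theorem}

\begin{theorem}\label{main}
There is a constant $C_*$ such that the following holds for all $c$ and $Z$ satisfying \eqref{Zc}.
\begin{itemize}
\item[(i)] If $N< Z+ 1$, then $H_N$ has infinitely many eigenvalues below $E_{N- 1}$.
\item[(ii)] If $N> Z+ 1$, then $H_N$ has at most finitely many eigenvalues below $E_{N- 1}$.
\item[(iii)] If $N> Z+ C_*$, then $E_N= E_{N- 1}$, and $E_N$ is not an eigenvalue of $H_N$.
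\end{itemize}
\end{theorem}

\begin{remark}
For fixed $c$ the charge $Z$ is bounded. As in \cite{DS}, the point of (iii) is that $C_*$ does not depend on $c$. We do not compute $C_*$, and the proof gives nothing near the value $1$ expected for integer $Z$. We also do not decide whether the discrete spectrum is finite when $N= Z+ 1$.
\end{remark}

\begin{remark}
The proof can be read with $\Lambda= 1$ and $T= -\Delta/2$, in which case all commutator terms vanish. It then gives another proof of the atomic bound of \cite{OAI} and excludes ground states at the threshold, which are not treated there.
\end{remark}

We write $A[\cdot, \cdot]$ and $A[\cdot]$ for the sesquilinear and quadratic forms of $A$. Inequalities between operators are meant as forms, and multiplication operators are compressed to $\mathfrak H^N$. The letter $C$ denotes universal constants, $C_\eta$ constants depending only on $\eta$, and $C'$ constants which may depend on $N, Z, c$ and other fixed data. $B(\y, R)$ is the ball of radius $R$ about $\y$, and $\Num(\Omega)$ is the number of electrons in $\Omega$. The operators $a(f)$ and $a^*(f)$ annihilate and create an electron in the state $f$.

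A real function $W$ is called \emph{admissible} if $|W(\x)|\le \min\{Z/|\x|, Z^2\}$. We put $H_N^W:= H_N+ \sum_nW(\x_n)$ and $E_N^W:= \inf\sigma(H_N^W)$.

For a normalized $\Psi\in\mathfrak H^N$ let $\langle A\rangle:= A[\Psi]$. We regard $\psi:= \sqrt N\Psi$ as a function of $\x= \x_N$. Its value $\Psi_\x$ at $\x$ is a quadruple of $(N- 1)$--electron states. When $W$ and an energy $E\le E_{N- 1}^W$ are given, we set
\[
\rho(\x):= \|\Psi_\x\|^2, \qquad \mu(\x):= (H_{N- 1}^W- E)[\Psi_\x]\ge 0.
\]
Thus $\rho$ is the electron density; we write $\rho(\Omega):= \int_\Omega\rho$. Finally, let
\begin{equation}\label{Phi}
v_\ell(\x):= \frac1{\max\{|\x|, \ell\}}, \qquad \Phi_\ell(\x):= \frac Z{|\x|}- \sum_jv_\ell(\x- \x_j),
\end{equation}
where the sum runs over all electrons of the state on which $\Phi_\ell(\x)$ acts. The screened potential $\Phi_\ell(\x)$ increases with $\ell$ and is subharmonic in $\x\neq 0$. By Newton's theorem, for $\ell< |\x|$ it is the mean of $\Phi_0$ over the sphere of radius $\ell$ about $\x$.

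Theorem~\ref{HVZ} is proved in Sections~\ref{easy} and \ref{hard}. The three parts of Theorem~\ref{main} are proved in Sections~\ref{existence}, \ref{finiteness} and \ref{absence}.

\section{Technical Lemmata}\label{facts}

\subsection{One--Particle Estimates}

The operator $h:= H_1$ has no essential spectrum below zero \cite{EPS}. By \cite[Theorem~2.1]{FSW}, for all $Z\le Z_c$ its $n$th eigenvalue in the channel with angular momenta $j$ and $l= j\pm\frac12$ is at least $-CZ^2(n+ l)^{-2}$. There are $2m^2$ states with $n+ l= m$. Hence
\begin{equation}\label{hydrogen}
h\ge -CZ^2, \qquad \sum_{n= 1}^Nh_n\ge -CZ^2N^{1/3}\quad\text{on }\mathfrak H^N.
\end{equation}

For $Z= Z_c$ the form norm $\|\cdot\|_+$ of $H_N$ does not control the kinetic energy. The following substitute is proved in Appendix~\ref{app}.

\begin{lemma}\label{domain}
Let $w$ be a real smooth function on $\mathbb R^3$, bounded with all its derivatives, and let $f\in\mathcal S_1$. Then $\sum_n\Lambda_nw(\x_n)$, $a(f)$ and $a^*(f)$ are bounded with respect to the form norms, and $\|a(f)\Psi\|_+\le C'\|f\|\|\Psi\|_+$. Sets bounded in $\|\cdot\|_+$ are precompact in $L_{2, \mathrm{loc}}$.
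\end{lemma}

The explicit kernels of $\Lambda$ \cite[formula~(3.2)]{MV} and of $T$ \cite[Theorem~7.12]{LL} are given by modified Bessel functions. They show that off the diagonal
\begin{equation}\label{kernel}
|\Lambda(\x, \y)|\le C|\x- \y|^{-3}e^{-3c|\x- \y|/4},
\end{equation}
and that
\begin{equation}\label{J}
T[f]= \iint J(\x- \y)|f(\x)- f(\y)|^2d\x\,d\y, \quad 0\le J(\z)\le Cc|\z|^{-4}e^{-3c|\z|/4}.
\end{equation}

Let $k(\z):= |\z|^{-2}e^{-c|\z|/4}$, so that $\|k\|_1= C/c$. For $f\ge 0$ and $Y(\x)= |\x- \y|^{-1}$ with any $\y$ we have
\begin{equation}\label{k}
\|k* f\|\le \frac Cc\|f\|, \quad \|Y(k* f)\|\le C\|f\|, \quad \|Y^{1/2}(k* f)\|\le \frac Cc\|Y^{1/2}f\|.
\end{equation}
The first bound is Young's inequality. The second is Hardy's inequality, because $k\le |\z|^{-2}$ and convolution with $|\z|^{-2}$ is a multiple of $(-\Delta)^{-1/2}$. The third follows from $(k* f)^2\le \|k\|_1\,k* f^2$ and Newton's bound $k* Y\le \|k\|_1Y$.

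\begin{lemma}\label{commutator}
Let $\chi\ge 0$ be bounded and Lipschitz. Put $\omega:= \|\nabla\chi\|_\infty$ and $\theta(\x):= \exp\big(-c\operatorname{dist}(\x, \operatorname{supp}\chi)/4\big)$. Then
\begin{align}
\big|\Re T[f, \chi^2f]- T[\chi f]\big|&\le C\omega^2\|\theta f\|^2,\label{IMS}\\
\big|[\chi, \Lambda]f\big|&\le C\omega\,k* |f|,\label{comm1}\\
\big|[\chi^2, \Lambda]f\big|&\le C(\omega\chi+ c^{-1}\omega^2\theta)\,k* (\theta|f|).\label{comm2}
\end{align}
\end{lemma}
\begin{proof}{}
If $\chi(\x)\neq \chi(\y)$, one of the two points lies in the support of $\chi$, and so $e^{-c|\x- \y|/4}\le \theta(\x)\theta(\y)$. By \eqref{J} the left side of \eqref{IMS} is at most
\[
\iint J(\x- \y)\big(\chi(\x)- \chi(\y)\big)^2|f(\x)||f(\y)|\,d\x\,d\y\le Cc\omega^2\big\langle\theta|f|, k* (\theta|f|)\big\rangle,
\]
and \eqref{k} gives \eqref{IMS}. Inequality \eqref{comm1} follows directly from \eqref{kernel}. For \eqref{comm2} use \eqref{kernel}, the bound
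\[
|\chi(\x)^2- \chi(\y)^2|\le 2\chi(\x)\omega|\x- \y|+ \omega^2|\x- \y|^2,
\]
and $|\z|e^{-c|\z|/4}\le C/c$.
\end{proof}

\subsection{Removal of an Electron}

Let $W$ be admissible and $E\le E_{N- 1}^W$. The $N$th electron moves in the potential
\[
U:= -\frac Z{|\x|}+ W(\x)+ V, \qquad V:= \sum_{j< N}\frac1{|\x- \x_j|}.
\]
For $w$ as in Lemma~\ref{domain} and $\Psi\in\mathcal S_N$ we have $\Lambda w\psi= w\psi- [w, \Lambda]\psi$, where $T$, $\Lambda$ and $w$ act on the variable $\x$. Since $\Lambda$ commutes with $T$ and with $H_{N- 1}^W$, antisymmetry gives
\begin{equation}\label{identity}
\int w\mu+ \Re T[\psi, w\psi]+ (wU)[\psi]= \Re\big\langle U\psi, [w, \Lambda]\psi\big\rangle+ \mathcal E_w,
\end{equation}
with $\mathcal E_w:= \Re\,(H_N^W- E)\big[\Psi, \sum_n\Lambda_nw(\x_n)\Psi\big]$.

We shall derive inequalities from \eqref{identity} for $\Psi\in\mathcal S_N$, applying the one--particle estimates at fixed $\x_1, \dots, \x_{N- 1}$. Each term of the resulting inequalities is continuous in $\|\cdot\|_+$ (for $\mathcal E_w$ by Lemma~\ref{domain}), except for a nonnegative closed form $T[\chi\psi]$ on the smaller side. They therefore extend to the form domain. For a normalized $\Psi$ in the operator domain, $|\mathcal E_w|\le N\|w\|_\infty\|(H_N^W- E)\Psi\|$.

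\begin{lemma}\label{lieb}
Let $W$ be admissible and $E\le E_{N- 1}^W$. For normalized $\Psi$ in the domain of $H_N^W$ and $R\ge C/Z$,
\begin{equation}\label{tail}
\int_{|\x|\ge R}\mu\le \frac{CZN}R+ 2N\big\|(H_N^W- E)\Psi\big\|.
\end{equation}
If $H_N^W\Psi= E\Psi$, then $\int|\x|\mu< \infty$ and $N\le C_0Z$ with a universal constant $C_0$.
\end{lemma}
\begin{proof}{}
Let $L= L_0/Z$, with a universal $L_0\ge 1$ chosen below, and let $R\ge L$. Put
\[
w:= \frac{d}{1+ d/R}, \qquad d(\x):= \sqrt{|\x|^2+ L^2}.
\]
Then $L/2\le w\le R$, $w(0)\le L$, $|\nabla w|\le 1$ and $|\partial^2w|\le C/L$. The function $w_1:= w- w(0)$ satisfies $0\le w_1\le |\x|$. Being nonnegative with second derivatives bounded by $C/L$, it obeys $|\nabla\sqrt{w_1}|^2\le C/L$.

We apply \eqref{hydrogen} to the constant part $w(0)$ and \eqref{IMS} to $w_1$. As $\|\psi\|^2= N$, this gives
\[
\Re T[\psi, w\psi]+ \big(w(W- Z/|\x|)\big)[\psi]\ge -C(LZ^2+ L^{-1}+ Z)N.
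\]
By \eqref{comm1} and the last two bounds in \eqref{k},
\[
\big|\big\langle U\psi, [w, \Lambda]\psi\big\rangle\big|\le CZN+ Cc^{-1}V[\psi]\le CZN+ CL_0^{-1}(wV)[\psi].
\]
We fix $L_0$ so that $CL_0^{-1}\le 1/2$. Then \eqref{identity} yields
\[
\int w\mu+ \frac12\Big\langle\sum_{n\neq j}\frac{w(\x_n)}{|\x_n- \x_j|}\Big\rangle\le CZN+ NR\big\|(H_N^W- E)\Psi\big\|.
\]
Since $w\ge R/2$ for $|\x|\ge R$, this proves \eqref{tail}. For an eigenfunction let $R\to\infty$, so that $w\uparrow d\ge |\x|$. The triangle inequality gives $\int|\x|\mu+ N(N- 1)/4\le CZN$.
\end{proof}

From now on we fix $\chi_0\in C_0^\infty(B(0, 1))$ with $0\le \chi_0\le 1$ and $\chi_0= 1$ on $B(0, 1/2)$.

\begin{lemma}\label{removal}
Let $W$ be admissible, and let $\Psi$ be a normalized eigenfunction of $H_N^W$ with eigenvalue $E\le E_{N- 1}^W$.

(a) Let $W= 0$ and $0< \varepsilon< 1$. If $\chi\ge 0$ is smooth, bounded with all its derivatives, and vanishes near the origin, then
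\[
\int\chi^2\mu+ \Big((1- \varepsilon)V- (1+ \varepsilon)\frac Z{|\x|}\Big)[\chi\psi]\le \frac{CN}\varepsilon\|\nabla\chi\|_\infty^2.
\]

(b) If $Z^{-1/2}\le \ell\le |\y|/2$ and $\chi(\x)= \chi_0\big((\x- \y)/\ell\big)$, then
\[
\int\chi^2\mu+ T[\chi\psi]- \int\chi(\x)^2\big(\Phi_{\ell/20}(\x)- W(\x)\big)[\Psi_\x]\,d\x\le \frac C{\ell^2}\big(\rho(B(\y, 2\ell))+ 1\big).
\]
\end{lemma}
\begin{proof}{}
By Lemma~\ref{lieb}, $N\le C_0Z\le C_0c$. We take $w= \chi^2$ in \eqref{identity} and use the notation of Lemma~\ref{commutator}. Suppose that on the support of $\chi$
\[
|U|\le U_1+ U_2, \qquad 0\le U_1\le \frac{2Z}{|\x|}+ V, \qquad U_2\ \text{a constant}.
\]
Let $g:= k* (\theta|\psi|)$. Both $|U|$ and $U_1$ are dominated by Coulomb potentials of total charge at most $Cc$. Hence \eqref{k} gives
\[
\|Ug\|\le Cc\|\theta\psi\|, \qquad \|U_1^{1/2}g\|^2\le \|U_1g\|\|g\|\le C\|\theta\psi\|^2.
\]
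By \eqref{comm2} and the Schwarz inequality, for $0< \varepsilon\le 1$,
\[
\big|\big\langle U\psi, [\chi^2, \Lambda]\psi\big\rangle\big|\le \varepsilon U_1[\chi\psi]+ C\Big(\frac{\omega^2}\varepsilon+ \frac{\omega U_2}c\Big)\|\theta\psi\|^2.
\]
Together with \eqref{IMS} this shows, for the eigenfunction $\Psi$, that
\[
\int\chi^2\mu+ T[\chi\psi]+ (U- \varepsilon U_1)[\chi\psi]\le C\Big(\frac{\omega^2}\varepsilon+ \frac{\omega U_2}c\Big)\int\theta^2\rho.
\]
For (a) take $U_1= Z/|\x|+ V$ and $U_2= 0$. For (b) take
\[
\varepsilon= 1, \qquad U_1= V- \sum_{j< N}v_{\ell/20}(\x- \x_j), \qquad U_2= CZ/\ell.
\]
Then $U- U_1= W- \Phi_{\ell/20}$ and $\omega\le C/\ell$. Moreover $\int\theta^2\rho\le \rho(B(\y, 2\ell))+ Ne^{-c\ell/2}$, and the last term is at most $C_0Ze^{-\sqrt Z/2}\le C$.
\end{proof}

\subsection{Addition of an Electron}

Let $\mathbf e:= (1, 0, 0, 0)^\top$. For $\varphi\in C_0^\infty(\mathbb R^3)$ and $f= \Lambda(\varphi\mathbf e)$ we have, up to a sign,
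\begin{equation}\label{annihilation}
a(f)\Psi= \int\overline{\varphi(\x)}\,\Psi_{\x, 1}\,d\x,
\end{equation}
where $\Psi_{\x, 1}$ is the first component of $\Psi_\x$.

\begin{lemma}\label{addition}
Let $W$, $\Psi$ and $E$ be as in Lemma~\ref{removal}, or let $\Psi$ be the vacuum and $E= 0$. Put $\mathcal V:= Z/|\x|- W- \rho* |\x|^{-1}$. Then for $f= \Lambda(\varphi\mathbf e)$
\[
(H_{N+ 1}^W- E)[a^*(f)\Psi]\le C\|\nabla\varphi\|^2- \int\mathcal V|\varphi|^2+ (H_{N- 1}^W- E)[a(f)\Psi],
\]
where the last term is absent for the vacuum.
\end{lemma}
\begin{proof}{}
Write $a= a(f)$, and let $A$ act as $H_n^W- E$ on each $\mathfrak H^n$. With $\{\cdot, \cdot\}$ the anticommutator,
\[
aAa^*= \big\{a, [A, a^*]\big\}+ a^*Aa+ aa^*A- Aa^*a.
\]
By the anticommutation relations, the expectation of the first term on the right equals $(T- \mathcal V)[f]$ minus the exchange integral. The latter is nonnegative, because $|\x|^{-1}$ is positive definite. This computation is valid on $\mathcal S_N$, and the resulting inequality extends to the form domain by Lemma~\ref{domain}. The last two terms have zero expectation in the eigenstate $\Psi$.

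It remains to replace $f$ by $\varphi\mathbf e$. We have $T[f]\le \frac12\|\nabla\varphi\|^2$. The symbol of $\Lambda$ satisfies
\[
|\mathbf e- \Lambda(\p)\mathbf e|^2= \frac12\Big(1- \big(1+ |\p|^2/c^2\big)^{-1/2}\Big)\le \frac{|\p|^2}{4c^2},
\]
so $\|f- \varphi\mathbf e\|\le \|\nabla\varphi\|/(2c)$. Since $N\le C_0Z$, Hardy's inequality gives $\|\mathcal Vf\|+ \|\mathcal V\varphi\|\le CZ\|\nabla\varphi\|$. Hence $|\mathcal V[f]- \mathcal V[\varphi\mathbf e]|\le C\|\nabla\varphi\|^2$.
\end{proof}

\section{Proof of Theorem~\ref{HVZ}: ``Easy Part''}\label{easy}

Let $\lambda\ge 0$ and $\varepsilon> 0$, and let $\|\cdot\|_-$ be the norm dual to $\|\cdot\|_+$. Choose normalized $\phi\in\mathcal S_{N- 1}$ and $f\in\mathcal S_1$ with
\[
\|(H_{N- 1}- E_{N- 1})\phi\|_-\le \varepsilon, \qquad \|(T- \lambda)f\|\le \varepsilon,
\]
and let $f_\y:= f(\cdot- \y)$. As $|\y|\to\infty$ we have $\|U(\phi\otimes f_\y)\|\to 0$ and $a(f_\y)\phi\to 0$, whence $\|a^*(f_\y)\phi\|\to 1$. For $\Xi\in\mathcal S_N$,
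\begin{multline*}
\big|(H_N- E_{N- 1}- \lambda)[a^*(f_\y)\phi, \Xi]\big|\\ \le \varepsilon\|a(f_\y)\Xi\|_++ \sqrt N\big(\varepsilon+ \|U(\phi\otimes f_\y)\|\big)\|\Xi\|.
\end{multline*}
By Lemma~\ref{domain}, $\|(H_N- E_{N- 1}- \lambda)a^*(f_\y)\phi\|_-\le C'\varepsilon$ for large $|\y|$, with $C'$ independent of $\varepsilon$. So the whole half--line $[E_{N- 1}, \infty)$ belongs to the spectrum, and therefore to the essential spectrum. In particular $E_N\le E_{N- 1}$.

\section{Proof of Theorem~\ref{HVZ}: ``Hard Part''}\label{hard}

For later use we show that for every admissible $W$
\begin{equation}\label{hard claim}
\sigma_{\mathrm{ess}}(H_N^W)\subset [E_{N- 1}^W, \infty).
\end{equation}
Suppose that $\delta:= E_{N- 1}^W- E> 0$ and that $\Psi_m\rightharpoonup 0$ is a normalized Weyl sequence for $E$. It is bounded in $\|\cdot\|_+$, so it tends to zero in $L_{2, \mathrm{loc}}$ by Lemma~\ref{domain}. Thus $\liminf_m\int_{|\x|\ge R}\rho_m\ge 1$ for every $R$. Since $\mu_m\ge \delta\rho_m$, inequality \eqref{tail} gives $\delta\le CZN/R$, which is false for large $R$.

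\section{Existence of Eigenvalues}\label{existence}

We prove part (i) of Theorem~\ref{main} by induction on $N< Z+ 1$. Let $\Psi$ be a normalized ground state of $H_{N- 1}$ (the vacuum if $N= 1$), and let $\rho, \mu$ belong to $\Psi$ and $E= E_{N- 1}$.

Fix an $m$--dimensional space of radial functions in $C_0^\infty(\{1< |\x|< 2\})$. Let $\varphi\neq 0$ be the dilation by $R$ of one of its elements, and let $f= \Lambda(\varphi\mathbf e)$. By Newton's theorem
\[
\int\mathcal V|\varphi|^2\ge \frac{Z- N+ 1}{2R}\|\varphi\|^2.
\]
By \eqref{annihilation} and the Schwarz inequality, the last term in Lemma~\ref{addition} is at most $\|\varphi\|^2\int_{|\x|\ge R}\mu$. This integral is $o(1/R)$, because $\int|\x|\mu< \infty$ by Lemma~\ref{lieb}. Consequently
\[
(H_N- E_{N- 1})[a^*(f)\Psi]\le \Big(\frac{C'}{R^2}- \frac{Z- N+ 1}{2R}+ o\Big(\frac1R\Big)\Big)\|\varphi\|^2< 0
\]
for large $R$, uniformly on the chosen space. In particular the linear map $\varphi\mapsto a^*(f)\Psi$ is injective there. By Theorem~\ref{HVZ} and the variational principle, $H_N$ has at least $m$ eigenvalues below $E_{N- 1}$, and $m$ is arbitrary.

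\section{Finiteness of the Discrete Spectrum}\label{finiteness}

Let $N> Z+ 1$ and $E_*:= E_{N- 1}$. Let $m$ be the smallest integer with $E_m= E_*$. Part (i) shows that $m\ge Z$.

\paragraph{1.}
Let $P_R$ be the indicator function of the configurations with $\Num(B(0, R))< m$. We claim that for $m- 1\le n\le N- 1$ and every $\varepsilon> 0$ there are $R$ and $C'$ with
\begin{equation}\label{core}
P_R\le \varepsilon+ C'(H_n- E_*)\quad\text{on }\mathfrak H^n.
\end{equation}
For $n= m- 1$ this holds because $E_{m- 1}> E_*$.

Let $n\ge m$ and assume \eqref{core} for $n- 1$; it remains true if $R$ is increased. If $P_R= 1$, then some electron lies outside $B(0, R)$, and fewer than $m$ of the others lie inside. Hence for normalized $\Psi$ in the domain of $H_n$, by \eqref{tail} with $E= E_*$,
\[
\langle P_R\rangle\le \int_{|\x|\ge R}(\varepsilon\rho+ C'\mu)\le n\varepsilon+ C'\Big(\frac{CZn}R+ 2n\|(H_n- E_*)\Psi\|\Big).
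\]
For large $R$ and small $\delta$ this is at most $(n+ 1)\varepsilon$ on the spectral subspace $\{H_n\le E_*+ \delta\}$. Splitting an arbitrary state according to this subspace gives $P_R\le 2(n+ 1)\varepsilon+ 2(H_n- E_*)/\delta$, which proves the claim.

It follows that for every $\varepsilon> 0$ there are $R_0$ and $C'$ with
\begin{equation}\label{core2}
\Num(B(0, R_0))\ge Z- \varepsilon- C'(H_{N- 1}- E_*)\quad\text{on }\mathfrak H^{N- 1}.
\end{equation}

\paragraph{2.}
Let $\Psi$ be a normalized eigenfunction of $H_N$ with eigenvalue $E< E_*$, and let $0< \varepsilon< 1/2$. Let $\zeta(\x)= \zeta_0(|\x|/R)^2$, where $\zeta_0$ is smooth and nondecreasing, with $\zeta_0= 0$ on $[0, 1]$ and $\zeta_0= 1$ on $[2, \infty)$. We apply Lemma~\ref{removal}(a) with $\chi^2= \zeta|\x|/(1+ |\x|/R_1)$, for which $|\nabla\chi|^2\le C/R$. Letting $R_1\to\infty$ we obtain
\begin{equation}\label{far}
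\int|\x|\zeta\mu+ (1- \varepsilon)\Big\langle\sum_{n\neq j}\frac{\zeta_nr_n}{r_n+ r_j}\Big\rangle\le (1+ \varepsilon)Z\int\zeta\rho+ \frac{CN}{\varepsilon R},
\end{equation}
where $r_n= |\x_n|$ and $\zeta_n= \zeta(\x_n)$.

Let $R\ge R_0/\varepsilon$. A term with $r_j< R_0$ is at least $(1- \varepsilon)\zeta_n$. For pairs with $r_n, r_j\ge R_0$ we use the monotonicity of $\zeta_0$ in the form $\zeta_nr_n+ \zeta_jr_j\ge \frac12(\zeta_n+ \zeta_j)(r_n+ r_j)$. Thus
\[
\sum_{n\neq j}\frac{\zeta_nr_n}{r_n+ r_j}\ge \sum_n\zeta_n\Big(\frac{N- 1}2+ \Big(\frac12- \varepsilon\Big)\Num(B(0, R_0))\Big).
\]
We now apply \eqref{core2} to $\Psi_\x$. The resulting term $C'\int\zeta\mu$ is absorbed by the first term of \eqref{far} when $R\ge C'$. What remains is
\[
\Big(\frac{N- 1- Z}2- CN\varepsilon\Big)\int\zeta\rho\le \frac{CN}{\varepsilon R}.
\]

We fix $\varepsilon$ so that the bracket is positive. Then $\int_{|\x|\ge 2R}\rho\to 0$ as $R\to\infty$, uniformly over all eigenfunctions with $E< E_*$. These eigenfunctions are bounded in $\|\cdot\|_+$, so by Lemma~\ref{domain} they form a precompact set. An orthonormal family of them is therefore finite, which proves part (ii).

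\section{Absence of Bound States}\label{absence}

For $Z$ below any fixed universal bound, part (iii) follows from Lemma~\ref{lieb} and Theorem~\ref{HVZ}. In this section we may therefore assume that $Z$ exceeds a large universal constant.

\subsection{Ground States over All Particle Numbers}

Let $W$ be admissible. If $E_N^W< E_{N- 1}^W$, then $E_N^W$ is an eigenvalue by \eqref{hard claim}, and so $N\le C_0Z$ by Lemma~\ref{lieb}. Hence $E^W:= \min_NE_N^W$ exists, and it is an eigenvalue for the smallest $N$ at which it is attained. We define on Fock space
\[
K^W:= \bigoplus_{N\ge 0}(H_N^W- E^W)\ge 0.
\]
A \emph{ground state} of $K^W$ is a normalized vector of its kernel with a definite particle number $N$. Ground states exist, and all of them have $N\le C_0Z$. The operator inequalities below are meant to hold for every particle number.

\begin{lemma}\label{local}
Let $\Psi$ be a ground state of $K= K^W$, and let $\y, \ell, \chi$ be as in Lemma~\ref{removal}(b). Suppose that for some $M\in\mathbb R$ and $\tau\ge 0$
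\begin{equation}\label{hyp}
\Phi_{\ell/20}(\x)- W(\x)\le M- \tau\Num(B(\y, \ell/2))+ K/2\quad\text{for all }\x\in B(\y, \ell).
\end{equation}
Put $\nu:= \rho(B(\y, \ell/2))$ and $n:= \int\chi^2\rho\ge \nu$. Then for $0\le \lambda\le c^2$
\[
\frac12\int\chi^2\mu+ \tau\nu(\nu- 1)+ (\lambda- M)n\le C\ell^3\lambda^{5/2}+ \frac C{\ell^2}\big(\rho(B(\y, 2\ell))+ 1\big).
\]
\end{lemma}
\begin{proof}{}
We apply \eqref{hyp} to $\Psi_\x$ in Lemma~\ref{removal}(b), noting that $K[\Psi_\x]= \mu(\x)$. With $\Num= \Num(B(\y, \ell/2))$,
\[
\int\chi(\x)^2\Num[\Psi_\x]\,d\x\ge \langle\Num(\Num- 1)\rangle\ge \nu(\nu- 1).
\]
By the Pauli principle the one--particle density matrix of $\Psi$ is at most $1$. The set of momenta with $T(\p)< \lambda$ lies in $\{|\p|^2< 3\lambda\}$. Therefore
\[
T[\chi\psi]\ge \lambda n- \lambda\operatorname{tr}\big(\chi I_{\{T< \lambda\}}\chi\big)\ge \lambda n- C\ell^3\lambda^{5/2},
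\]
where $I_{\{T< \lambda\}}$ is the spectral projector of $T$.
\end{proof}

\subsection{Upper Bound on the Screened Potential}

In the next two lemmata we assume that
\begin{equation}\label{q}
|W(\x)|\le \min\{q/|\x|, Z^2/2\}, \qquad 0\le q\le Z/2.
\end{equation}

\begin{lemma}\label{upper}
Let $K= K^W$. For all $s\ge 4$ and $r= |\y|> 0$,
\[
\Phi_{r/32}(\y)\le Cg_s(r)+ K/s, \qquad g_s(r):= r^{-4}+ (s+ q)/r.
\]
\end{lemma}
\begin{proof}{}
Let $M_s(\y):= \sup\sigma\big(\Phi_{|\y|/32}(\y)- K/s\big)$, so that $M_s(\y)\le Z/|\y|$. Then
\[
S:= \sup_{s\ge 4,\ \y\neq 0}\frac{M_s(\y)}{g_s(|\y|)}
\]
is finite. We have to bound $S$ by a universal constant, and may assume $S\ge 132$. Choose $s$ and $\y$ with $M:= M_s(\y)\ge Sg_s(r)/2$, where $r= |\y|$, and put $\ell:= r/32$. From $M\le Z/r$ we get $s\le Z/66$ and $r\ge Z^{-1/3}$. Since $v_\ell(\x- \y)\le 33/|\x|$, the potential $\widetilde W:= W+ sv_\ell(\cdot- \y)$ is admissible, and
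\[
\widetilde K:= K^{\widetilde W}= K- s\Phi_\ell(\y)+ sM.
\]
Let $\Psi$ be a ground state of $\widetilde K$. Then
\begin{equation}\label{mean}
\langle\Phi_\ell(\y)\rangle= M+ \langle K\rangle/s\ge M.
\end{equation}

\paragraph{1.}
By the definition of $S$, $M_{2s}(\y)\le 2Sg_s(r)\le 4M$. Hence $s\Phi_\ell(\y)\le K/2+ 4sM$, and so $K\le 2\widetilde K+ 8sM$. For $|\x- \y|\le r/2$ we have $g_s(|\x|)\le 16g_s(r)$, and therefore
\begin{equation}\label{near}
\Phi_{|\x|/32}(\x)\le 32M+ K/s\le 40M+ \widetilde K/2.
\end{equation}
Averaging over the sphere $|\x- \y|= r/2$ gives $\langle\Phi_{r/2}(\y)\rangle\le 40M$. On the other hand,
\[
\Phi_{r/2}(\y)- \Phi_\ell(\y)\ge \frac2r\,\Num(B(\y, r/4)).
\]
With \eqref{mean} we find $\rho(B(\y, r/4))\le 20Mr$.

On $B(\y, r/8)$ we have $|\widetilde W|\le Cg_s(r)\le CM$. By \eqref{near}, Lemma~\ref{local} applies to this ball with $CM$ in place of $M$ and $\tau= \lambda= 0$. Since $r^{-2}\le g_s(r)\le M$ and $Mr\ge 1$, it yields
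\begin{equation}\label{mu}
\int_{B(\y, 2\ell)}\mu\le CM^2r.
\end{equation}

\paragraph{2.}
We now replace the added classical charge by an electron. Let $\xi$ be real, smooth, radial about $\y$ and supported in $\ell< |\x- \y|< 2\ell$, with $\|\xi\|= 1$, $\xi^2\le Cr^{-3}$ and $\|\nabla\xi\|\le C/r$. Put $f_\p:= \Lambda(\xi e^{i\p\cdot\x}\mathbf e)$. By Newton's theorem and \eqref{mean}, the potential $\mathcal V$ of Lemma~\ref{addition} satisfies
\[
\int\mathcal V\xi^2\ge \langle\Phi_\ell(\y)\rangle- Cg_s(r)\ge M- Cg_s(r).
\]
As $\widetilde K\ge 0$, that lemma gives
\[
M\le C|\p|^2+ Cg_s(r)+ \widetilde K[a(f_\p)\Psi].
\]
By \eqref{annihilation}, Plancherel's theorem and \eqref{mu},
\[
\int_{\mathbb R^3}\widetilde K[a(f_\p)\Psi]\,d\p\le (2\pi)^3\int\xi^2\mu\le CM^2r^{-2}.
\]
We average over $|\p|^2\le \varepsilon M$ with a small universal $\varepsilon$. This gives $M\le Cg_s(r)+ CM^{1/2}r^{-2}$. Hence $M\le Cg_s(r)$, and $S\le C$.
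\end{proof}

\subsection{Local Number of Electrons}

We shall compare the screened potential with the function
\[
u(r):= \frac1{r(\sqrt r+ Z^{-1/6})^6}.
\]
It changes by at most a universal factor when $r$ is doubled, and
\begin{equation}\label{u}
2^{-6}\min\{Z/r, r^{-4}\}\le u(r)\le \min\{Z/r, r^{-4}\}, \qquad \Delta u\ge u^{3/2}.
\end{equation}
For the last inequality put $\sigma= \sqrt r+ Z^{-1/6}$. Then $\Delta u= r^{-1}(\sigma^{-6})''\ge \frac{21}2r^{-2}\sigma^{-8}$, while $u^{3/2}= r^{-3/2}\sigma^{-9}\le r^{-2}\sigma^{-8}$.

Let $r_*:= Z^{-2/5}$. On $[r_*, 1]$ we have $u\ge 2^{-6}r^{-7/2}$. Hence for every $\varepsilon> 0$ and all $r\ge r_*$
\begin{equation}\label{absorb}
\frac1{r^2}+ \frac1r\le \varepsilon u+ \frac{C_\varepsilon}{1+ r}, \qquad \frac1{r^4}\le \varepsilon u^{3/2}+ \frac{C_\varepsilon}{r(1+ r)^3}.
\end{equation}

\begin{lemma}\label{count}
Assume \eqref{q}, and let $\Psi$ be a ground state of $K^W$. Then for $r= |\y|> 0$
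\begin{equation}\label{macro}
\rho(B(\y, r/400))\le C\kappa(r), \qquad \kappa(r):= ru(r)+ 1+ q.
\end{equation}
If $0< \eta\le 10^{-5}$, $Z\ge \eta^{-10}$, $r\ge r_*$ and $\ell= \eta r$, then
\begin{equation}\label{micro}
\rho(B(\y, 9\ell))\le C\ell^3u(r)^{3/2}+ C\eta^{-2}r^{-1}+ C(1+ q).
\end{equation}
\end{lemma}
\begin{proof}{}
Lemma~\ref{upper} with $s= 4$ and the trivial bound $\Phi_\delta(\x)\le Z/|\x|$ give
\begin{equation}\label{field}
\Phi_{|\x|/32}(\x)- W(\x)\le C\kappa(|\x|)/|\x|+ K^W/4.
\end{equation}

Let $\nu(\y)$ be the left side of \eqref{macro} and $S:= \sup_\y\nu(\y)/\kappa(|\y|)\le N$. If $r\le Z^{-1/3}$, then $\nu/\kappa\le 64C_0$. Otherwise we apply Lemma~\ref{local} to the ball $B(\y, r/200)$. For $\x$ in this ball and $\x_j\in B(\y, r/400)$ we have
\[
(v_{r/4000}- v_{|\x|/32})(\x- \x_j)\ge 1/r.
\]
So \eqref{field} implies \eqref{hyp} with $\tau= 1/r$ and $M= C\kappa(r)/r$. A covering gives $\rho(B(\y, r/100))\le CS\kappa(r)$, and $r^{-1}\le C\kappa(r)$ in this range. The lemma with $\lambda= 0$ now yields $\nu^2\le C\kappa^2(S+ 1)$. Thus $S^2\le C(S+ 1)$, which proves \eqref{macro}.

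If $ru\le 1+ q$, then \eqref{micro} follows from \eqref{macro}. Otherwise $\kappa\le 2ru$. We apply Lemma~\ref{local} to $B(\y, 18\ell)$ with $\tau= 0$, $M= Cu(r)$ and $\lambda= 2M$. This is allowed by \eqref{field}, because $\ell\ge Z^{-1/2}$ and $\lambda\le CZ^{7/5}\le c^2$. Estimating the right side by \eqref{macro}, we get $un\le C\ell^3u^{5/2}+ C\ell^{-2}ru$, which gives \eqref{micro}.
\end{proof}

\subsection{The Energy of a Test Charge}

We fix $t:= 4\cdot 7^3$ and $K:= K^0$. Let $0< \eta\le 10^{-5}$, and assume that $Z$ is large depending on $\eta$. For $|\y|\ge r_*$ put
\[
F(\y):= \Phi_{\eta|\y|}(\y), \qquad m(\y):= \inf\sigma\big(F(\y)+ K/t\big).
\]
Thus $tm(\y)$ is the energy needed to place a positive charge $t$ on the sphere of radius $\ell= \eta|\y|$ about $\y$, not counting its self--energy. The potential $W_\y:= -tv_\ell(\cdot- \y)$ satisfies \eqref{q} with $q= 2t/\eta$, and
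\begin{equation}\label{Ky}
K_\y:= K^{W_\y}= K+ tF(\y)- tm(\y).
\end{equation}
Only particle numbers $N\le C_0Z$ matter in the definition of $m$. On these sectors $F(\y)$ is norm continuous and tends to zero at infinity. So $m$ is continuous and $m(\y)\to 0$ as $|\y|\to\infty$.

\begin{lemma}\label{start}
If $Z$ is large depending on $\eta$, then $m(\y)\ge Z/(2r)$ for $r_*\le r= |\y|\le 2r_*$.
\end{lemma}
\begin{proof}{}
Let $\Psi$ be a ground state of $K_\y$, so that $m(\y)\ge \langle F(\y)\rangle$. Its energy $E^{W_\y}$ is at most the vacuum energy $0$. By \eqref{hydrogen},
\[
\Big\langle\sum_{n< j}\frac1{|\x_n- \x_j|}\Big\rangle\le CZ^2N^{1/3}+ \frac{tN}\ell\le CZ^{7/3}.
\]
Let $R:= Z^{-11/30}$, which exceeds $2r$, and $\nu:= \rho(B(0, R))$. Then $\nu(\nu- 1)/(4R)\le CZ^{7/3}$, and so $\nu\le CZ^{59/60}$. Therefore
\[
\Big\langle\sum_jv_\ell(\y- \x_j)\Big\rangle\le \frac\nu\ell+ \frac{2N}R\le C\big(\eta^{-1}Z^{-1/60}+ Z^{-1/30}\big)\frac Zr\le \frac Z{2r}
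\]
for large $Z$.
\end{proof}

\begin{lemma}\label{barrier}
There are universal constants $\eta$, $\Gamma$ and $Z_0$ such that for $Z\ge Z_0$ and $|\y|\ge r_*$
\[
m(\y)\ge b(\y):= \eta^2u(|\y|)- \frac\Gamma{1+ |\y|}.
\]
\end{lemma}
\begin{proof}{}
We shall choose first $\eta$, and then $\Gamma\ge 1$ and $Z_0$ depending on $\eta$. No constant $C$ or $C_\eta$ below depends on $\Gamma$. By \eqref{u},
\begin{equation}\label{Laplace}
\Delta b\ge \eta^2u^{3/2}+ \frac{2\Gamma}{r(1+ r)^3}> 0.
\end{equation}

Suppose that the claim fails. The function $b- m$ is continuous, vanishes at infinity, and is nonpositive for $r_*\le |\y|\le 2r_*$ by Lemma~\ref{start}. So it attains a positive maximum at a point $\y$ with $r:= |\y|> 2r_*$. Put $\ell:= \eta r$ and $u:= u(r)$, and let $\Psi$ be a ground state of $K_\y$.

For $|\x|\ge r_*$ we have $F(\x)+ K/t\ge m(\x)\ge m(\y)+ b(\x)- b(\y)$. By \eqref{Ky} this is the operator inequality
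\begin{equation}\label{G}
G(\x):= F(\x)- F(\y)+ K_\y/t- b(\x)+ b(\y)\ge 0.
\end{equation}
We shall derive from it incompatible lower and upper bounds on $\rho(B(\y, 3\ell))$. Below, $\Av_\Omega$ denotes the mean over $\x\in\Omega$.

\paragraph{1.}
Let $L\le 7\ell$. On $B(\y, L)$ we have $F\le \Phi_{2\ell}$. By Newton's theorem, neither the nucleus nor an electron outside $B(\y, L+ 2\ell)$ contributes to $\Av_{B(\y, L)}\Phi_{2\ell}- \Phi_\ell(\y)$. Any other electron contributes at most $1/\ell$. Hence
\begin{equation}\label{average}
\Av_{B(\y, L)}G\le \frac{\Num(B(\y, L+ 2\ell))}\ell+ \frac{K_\y}t- \big(\Av_{B(\y, L)}b- b(\y)\big).
\end{equation}
The last bracket is at least $\frac{L^2}{10}\inf_{B(\y, L)}\Delta b$. We take $L= \ell$ and the expectation in $\Psi$. From \eqref{G} and \eqref{Laplace} we obtain
\begin{equation}\label{many}
\frac{\rho(B(\y, 3\ell))}{\ell^3}\ge \frac1C\Big(\eta^2u^{3/2}+ \frac\Gamma{r(1+ r)^3}\Big).
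\end{equation}

\paragraph{2.}
Next we bound $\Num:= \Num(B(\y, 9\ell))$ as an operator. Let $\widetilde W$ be $W_\y$ minus $t/\ell$ times the indicator function of $B(\y, 9\ell)$. It satisfies \eqref{q} with $q= 4t/\eta$. Let $n_0$ be the right side of \eqref{micro} for this $q$. Evaluating the energy in a ground state of $K^{\widetilde W}$, we find $E^{\widetilde W}\ge E^{W_\y}- tn_0/\ell$. This means that $K_\y- t\Num/\ell\ge -tn_0/\ell$. Since $r^2u^{1/2}\le 1$, it follows that
\begin{equation}\label{number}
\frac\Num\ell\le C\eta^2u+ C_\eta\Big(\frac1{r^2}+ \frac1r\Big)+ \frac{K_\y}t.
\end{equation}

\paragraph{3.}
Let $\z\in B(\y, 6\ell)$ and $\delta:= 6\ell/20$. On $B(\z, \ell)$ the function $\Phi_\delta$ is subharmonic and $\Phi_\delta\le F$. Moreover, by \eqref{Ky},
\[
F(\y)- K_\y/t= m(\y)- K/t\le b(\y),
\]
so that $F\le G+ b$. Since $G\ge 0$, its mean over $B(\z, \ell)$ is at most $7^3$ times its mean over $B(\y, 7\ell)$. With \eqref{average} we get
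\[
\Phi_\delta(\z)\le \Av_{B(\z, \ell)}(G+ b)\le \sup_{B(\y, 7\ell)}b+ 7^3\Big(\frac\Num\ell+ \frac{K_\y}t\Big).
\]
The supremum is at most $C\eta^2u- \Gamma/(2+ 2r)$, and $|W_\y|\le t/\ell$. We insert \eqref{number}, recall that $t= 4\cdot 7^3$, and use the first inequality in \eqref{absorb}. If $\Gamma$ is large depending on $\eta$, the result is
\begin{equation}\label{small}
\Phi_\delta(\z)- W_\y(\z)\le C_1\eta^2u- \frac\Gamma{4(1+ r)}+ \frac{K_\y}2, \qquad \z\in B(\y, 6\ell),
\end{equation}
with a universal $C_1\ge 1$.

\paragraph{4.}
By \eqref{small}, Lemma~\ref{local} applies to $B(\y, 6\ell)$ with $\tau= 0$ and $\lambda= 2C_1\eta^2u\le c^2$. Using \eqref{macro} on the right side, we find
\[
\Big(C_1\eta^2u+ \frac\Gamma{4(1+ r)}\Big)\rho(B(\y, 3\ell))\le C\ell^3(\eta^2u)^{5/2}+ \frac{C_\eta(ru+ 1)}{r^2}.
\]
For $r\le 1$ we have $ru\ge 2^{-6}$. Hence $ru+ 1\le Cr\big(u+ (1+ r)^{-1}\big)$ for all $r$, and therefore
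\begin{equation}\label{few}
\frac{\rho(B(\y, 3\ell))}{\ell^3}\le C\eta^3u^{3/2}+ \frac{C_\eta}{r^4}.
\end{equation}
Comparison of \eqref{many} with \eqref{few} gives, with a universal $C_2$,
\[
\eta^2u^{3/2}+ \frac\Gamma{r(1+ r)^3}\le C_2\eta^3u^{3/2}+ \frac{C_\eta}{r^4}.
\]
We fix $\eta$ with $C_2\eta\le 1/2$. By the second inequality in \eqref{absorb}, the last term is at most $\frac12\eta^2u^{3/2}+ C_\eta r^{-1}(1+ r)^{-3}$. Choosing $\Gamma$ larger than this $C_\eta$, we reach a contradiction.
\end{proof}

\subsection{Completion of the Proof}

Let $Z\ge Z_0$, and let $\Psi$ be any ground state of $K$, with $N$ electrons. Lemma~\ref{barrier} gives $\langle F(\y)\rangle\ge m(\y)\ge -\Gamma/|\y|$, that is,
\[
\int|\y|\,v_{\eta|\y|}(\y- \x)\rho(\x)\,d\x\le Z+ \Gamma.
\]
Letting $|\y|\to\infty$, we obtain $N\le Z+ \Gamma$ by Fatou's lemma.

Since $K$ has a ground state and $E_N$ is nonincreasing in $N$, it follows that $E_N= E_{N- 1}= \min_nE_n$ for all $N> Z+ \Gamma$. An eigenfunction of $H_N$ with this eigenvalue would be a ground state of $K$ with more than $Z+ \Gamma$ electrons, which is impossible. This proves part (iii) of Theorem~\ref{main} with $C_*= \max\{\Gamma, C_0Z_0\}$.

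\appendix

\section{Proof of Lemma~\ref{domain}}\label{app}

We work on Schwartz functions in the range of $\Lambda^{\otimes N}$, without antisymmetrization. By \eqref{hydrogen}, $\|\cdot\|_+^2$ is equivalent to the sum of the nonnegative forms $h_n+ C'$ and $|\x_n- \x_j|^{-1}$. Antisymmetrization is a contraction for this sum. The terms not involving $\x_N$ commute with $\Lambda_Nw(\x_N)$ and with the partial inner product with $f$ in $\x_N$. This already gives the bound on $a(f)$.

Up to a constant, the remaining terms add up to the form of
\[
A:= T_N- Z/|\x_N|+ V.
\]
By Hardy's inequality $A$ maps $H^1$ in the variable $\x_N$ boundedly to $L_2$. Hence $|A[\Psi\otimes f]|\le C'\|\Psi\|^2$, which gives the bound on $a^*(f)$.

For the multiplier we may assume $1/4\le w\le 1/2$, and we put $\widetilde w:= \sqrt{1- w^2}$. By \cite[Lemma~1]{MV}, the commutator of $\Lambda$ with a function having bounded first and second derivatives is bounded from $L_2$ to $H^1$. Therefore $A[\Lambda_Nw\Psi]= A[w\Psi]+ O(\|\Psi\|^2)$, and the same holds for $\widetilde w$. With \eqref{IMS} we obtain
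\[
A[\Lambda_Nw\Psi]+ A[\Lambda_N\widetilde w\Psi]\le A[\Psi]+ C'\|\Psi\|^2.
\]
The second term on the left is at least $-C'\|\Psi\|^2$ by \eqref{hydrogen}. This proves the bound on $\sum_n\Lambda_nw(\x_n)$.

Finally, let $\Lambda^0$ be the positive spectral projector of $-i\al\cdot\nabla$. R.~Frank has shown \cite[first inequality in the proof of Theorem~5.1, with $t= 1/4$, $l= 1$]{Fr} that for $g\in\Lambda^0H^{1/2}$
\[
\Big(|\p|- \frac{Z_c}{c|\x|}\Big)[g]\ge C^{-1}\big\||\p|^{1/4}g\big\|^2- \|g\|^2.
\]
The symbol of $\Lambda- \Lambda^0$ is bounded by $C'(1+ |\p|)^{-1}$, so this operator maps $L_2$ to $H^1$. Also $T- c|\p|$ is bounded. Writing $f= \Lambda^0f+ (\Lambda- \Lambda^0)f$ for $f\in\mathcal S_1$, we get $\|f\|_{H^{1/4}}^2\le C'(h[f]+ C'\|f\|^2)$. Thus $\|\cdot\|_+$ controls the norm of $H^{1/4}(\mathbb R^{3N})$, and Rellich's theorem gives the local compactness.

\end{document}
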